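\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf #1.} }

\title{The limits of second-order regularity\\ for parabolic $p$-Laplace systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $p\in(1,\infty)$, $p\neq2$, and every large $n$, the homogeneous parabolic $p$-Laplace system in $\R^n$ is shown to have a locally Lipschitz solution whose gradient is H\"older continuous with no exponent above $\exp(-cn^{1/3})$. Thus the DiBenedetto--Friedman exponent necessarily decays faster than any power of the dimension. Moreover, the second-order $L^2$ estimate of Cianchi and Maz'ya has an $L^q$ version for all $q$ and all dimensions only when $p=2$. For $p\geq2$, the time derivative of a solution is always locally in $L^4$, and $4$ is the largest exponent with this property, already in the plane.
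\end{abstract}

\section{Introduction}

This paper is about the system
\begin{equation}\label{sys}
u_t-\dv(|\nabla u|^{p-2}\nabla u)=f\qquad\hbox{in }\Omega_T=\Omega\times(0,T).
\end{equation}
Here $p>1$, the set $\Omega\subset\R^n$ is open, $u$ takes values in $\R^N$, and $|\nabla u|$ is the Euclidean norm of the spatial gradient. Cianchi and Maz'ya \cite{CM} proved that the solution to the Cauchy--Dirichlet problem satisfies
\begin{equation}\label{max}
f\in L^q(\Omega_T)\quad\Longrightarrow\quad u_t\in L^q(\Omega_T),\quad |\nabla u|^{p-2}\nabla u\in L^q((0,T);W^{1,q}(\Omega))
\end{equation}
for $q=2$, for instance if $\Omega$ is bounded and convex and the initial datum vanishes. Their theorem covers equations for $p>1$ and systems for $p\geq2$. For the heat equation in a smooth domain, \eqref{max} holds for all $q\in(1,\infty)$. It is natural to ask whether the same is true when $p\neq2$. A more basic question is whether solutions with $f=0$ are substantially more regular than the classical theory predicts, which gives a H\"older continuous gradient with some small exponent.

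For systems, we answer both questions in the negative, for every $p\neq2$. If $N=n$ is large, we construct a self-similar solution for $t<0$, with $f=0$ and with continuous gradient, such that
\begin{equation}\label{loose}
u(x,0)=|x|^\alpha x,\qquad 0<\alpha\leq \exp(-c\,n^{1/3}).
\end{equation}
This solution is barely better than Lipschitz in space and $\frac12$-H\"older in time. In particular, $u_t$ is unbounded, and \eqref{max} fails for $q\geq n+3$.

We also determine how much integrability of $u_t$ survives. If $p\geq2$ and $f=0$, then $u_t\in L^4_{\rm loc}$ for all $n$ and $N$. For each $q>4$ there are planar solutions, with $p$ large, such that $u_t\notin L^q_{\rm loc}$.

The examples have the form $u=\lambda(|x|,t)\,x$. In high dimension $|\nabla u|$ is governed mainly by $\lambda$ rather than by its derivative, and thin spherical fronts form. If $p>2$, the front bounds a hole where $u=0$. If $p<2$, the gradient does not vanish for $t<0$, and $\lambda$ changes sign across the front. In both cases the front collapses to a point while hardly affecting the solution outside it.

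We close this section with some comments on earlier work. H\"older continuity of $\nabla u$ is due to DiBenedetto and Friedman \cite{DF1,DF2}. For bounded solutions it holds for all $p>1$; see \cite{Di}. Estimates for $u_t$ based on $L^2$ can be found in \cite{FS}. Equations behave much better than \eqref{loose}. If $N=1$ and $p>2$, then $u_t$ is locally bounded \cite{LLYZ}. Hence, by the recent proof of the $C^{p'}$ conjecture \cite{LO}, $\nabla u$ is H\"older continuous in $x$ with exponent $1/(p-1)$ in every dimension. For elliptic equations, the analogue of \eqref{max} is proved in \cite{DKM} for $1<q<2+\sigma_0$, with $\sigma_0=\sigma_0(n,p)>0$. For elliptic systems, it is conjectured in \cite{BDN} that $\nabla u\in C^1$ if $p\leq2$, and $|\nabla u|^{p-2}\nabla u\in C^1$ if $p\geq2$. By \eqref{loose}, even the Lipschitz version of these statements fails in the parabolic setting for each $p\neq2$. Our examples do not decide the stationary conjecture.

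For $p>2$, our phase plane construction is modelled on the focusing solutions of Aronson and Graveleau \cite{AG} for the porous medium equation. See \cite{GV} for the scalar $p$-Laplacian, and \cite{AGV} for limits of the focusing exponents. An $L^4$ estimate whose sharpness is detected by planar focusing solutions was found by David and Perthame \cite{DP} for the pressure gradient in porous medium flows.

\section{Main results}

A weak solution to
\begin{equation}\label{hom}
u_t=\dv(|\nabla u|^{p-2}\nabla u)
\end{equation}
is a function that belongs locally to $C_t(L^2_x)\cap L^p_t(W^{1,p}_x)$ and satisfies \eqref{hom} in the sense of distributions. Given $\alpha\geq0$, set
$$\kappa=2-(p-2)\alpha .$$
Only values of $\alpha$ with $\kappa>0$ will occur. Let $N=n$ and $\alpha>0$. By a \emph{focusing solution of order $\alpha$} we mean a weak solution to \eqref{hom} in $\R^n\times(-\infty,0)$ of the form
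\begin{equation}\label{ss}
u(x,t)=(-t)^{\frac{1+\alpha}\kappa}\,U\big((-t)^{-\frac1\kappa}x\big),\qquad U\in C^1(\R^n,\R^n),
\end{equation}
with the following two properties. First, $U$ is smooth for large $|x|$, where $|\nabla^2U|\leq C|x|^{\alpha-1}$. Second, $u$ and $\nabla u$ extend continuously to $\R^n\times(-\infty,0]$, and
$$u(x,0)=|x|^\alpha x .$$

\begin{theorem}\label{high}{\rm{\bf[Focusing solutions for every $p\neq2$]}}
Let $1<p<\infty$ and $p\neq2$. There exist positive constants $c$ and $n_0$, depending only on $p$, such that for $N=n\geq n_0$ system \eqref{hom} has a focusing solution of order
$$\alpha\leq\exp(-c\,n^{1/3}).$$
\end{theorem}

When $p$ is large, the flux $|\nabla u|^{p-2}\nabla u$ has a small H\"older exponent already in the plane.

\begin{theorem}\label{plane}{\rm{\bf[Focusing solutions in the plane]}}
If $N=n=2$ and $p$ is sufficiently large, then system \eqref{hom} has a focusing solution whose order satisfies
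$$(p-1)\alpha\leq\frac{30}{\log p}.$$
\end{theorem}

\begin{remark}\label{holder}{\rm{\bf[Optimality of the classical theory]}
A focusing solution can be continued past $t=0$ in any ball, by solving the Cauchy--Dirichlet problem with initial and lateral datum $|x|^\alpha x$. The singularity is then an interior one. Hence the best exponent in the DiBenedetto--Friedman theorem does not exceed $\exp(-cn^{1/3})$ for $N\geq n\geq n_0$. Furthermore, by \eqref{ss}, $u$ is H\"older continuous in time with no exponent above $(1+\alpha)/\kappa$. As $n\to\infty$, this number tends to $\frac12$, the exponent that follows from the mere boundedness of $\nabla u$.}
\end{remark}

\begin{corollary}\label{fail}{\rm{\bf[Failure of second-order estimates in $L^q$]}}
Assume that either

{\rm(i)} $p\neq2$, $N=n$ is sufficiently large depending on $p$, and $q\geq n+3$; or

{\rm(ii)} $N=n=2$, $q>4$, and $p$ is sufficiently large depending on $q$.

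\noindent Then there exist a ball $\Omega$, a time $T>0$ and $f\in L^\infty(\Omega_T)$ such that the weak solution to \eqref{sys} with zero initial and lateral data satisfies
$$u_t\notin L^q(\Omega_T)\qquad\hbox{and}\qquad|\nabla u|^{p-2}\nabla u\notin L^q((0,T);W^{1,q}(\Omega)).$$
\end{corollary}

Our last result identifies the integrability of $u_t$ that is common to all degenerate systems.

\begin{theorem}\label{four}{\rm{\bf[Sharp integrability of the time derivative]}}
Let $p\geq2$ and $n,N\geq1$. Every weak solution to \eqref{hom} satisfies $u_t\in L^4_{\rm loc}$. More precisely, set $Q_R=B_R(x_0)\times(t_0-M^{2-p}R^2,t_0)$. If $Q_{2R}$ is compactly contained in the domain of $u$ and $|\nabla u|\leq M$ in $Q_{2R}$, then
\begin{equation}\label{L4}
\bigg(\frac1{|Q_R|}\int_{Q_R}|u_t|^4\,dx\,dt\bigg)^{\frac14}\leq C(n,N,p)\,\frac{M^{p-1}}R .
\end{equation}
Conversely, if $n,N\geq2$, $q>4$, and $p$ is sufficiently large depending on $q$, then there is a weak solution with $u_t\notin L^q_{\rm loc}$.
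\end{theorem}

\begin{remark}{\rm{\bf[Scope]}
The exponent $4$ is sharp among exponents independent of $p$. We do not determine the best exponent for a given $p$, nor whether \eqref{max} holds for all $p\geq2$ when $2<q\leq4$. For $p<2$, our examples require $n$ to be large, and give no information on the range $2n/(n+2)<p<2$.}
\end{remark}

\section{Proofs}

We first reduce the construction of focusing solutions to a planar dynamical system. Let $p\neq2$ and $N=n\geq2$, and set
$$m=n-1,\qquad k=|p-2|.$$
We look for $U(x)=\lambda(r)x$, where $r=|x|$. The matrix $\nabla U$ is symmetric. It has the eigenvalue $\mu=(r\lambda)'$ in the radial direction, and the eigenvalue $\lambda$ with multiplicity $m$. Set $\varrho=|\nabla U|=(\mu^2+m\lambda^2)^{1/2}$. For functions of the form \eqref{ss}, system \eqref{hom} reads
\begin{equation}\label{ode}
(\varrho^{p-2}\mu)'+m\varrho^{p-2}\lambda'=\frac r\kappa\,(r\lambda'-\alpha\lambda).
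\end{equation}
Introduce the variables
$$s=\log r,\qquad z=\frac{r\lambda'}\lambda,\qquad \zeta=1+z=\frac\mu\lambda,\qquad y=\frac{r^2}{\kappa\varrho^{p-2}},$$
and denote differentiation in $s$ by a dot. Then $\dot\varrho/\varrho=z+\zeta\dot z/(m+\zeta^2)$, and \eqref{ode} becomes
$$\dot z+\zeta z+(p-2)\zeta\,\dot\varrho/\varrho+mz=y(z-\alpha).$$
Thus we obtain the autonomous system
\begin{equation}\label{ds}
\dot z=-gF,\qquad \dot y=y\,\big(2-(p-2)W\big),
\end{equation}
where
\begin{align}
D&=m+(p-1)\zeta^2,\qquad g=\frac{m+\zeta^2}D,\nonumber\\
F&=z\big(m+(p-1)\zeta\big)-y(z-\alpha),\label{F}\\
W&=z-\frac{\zeta F}D=\frac{y\zeta(z-\alpha)-mz^2}D=\frac{(y-m)z^2+y(z-\alpha\zeta)}D.\label{W}
\end{align}
Note that $g$ lies between $1$ and $1/(p-1)$.

Zeros of $\lambda$ correspond to $z=\infty$. The functions $g$ and $W$ are smooth in the variable $v=1/z$ near $v=0$, and
\begin{equation}\label{v}
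\dot v=g\,v^2F=g\,\big(p-1+(m+p-1)v-yv(1-\alpha v)\big).
\end{equation}
Hence \eqref{ds} is a smooth system on the cylinder $(\R\cup\{\infty\})\times[0,\infty)$. The circle $y=0$ is invariant. Since $\dot v=1$ when $v=0$, orbits pass through $z=\infty$ transversally, from $-\infty$ to $+\infty$.

Conversely, every orbit with $y>0$ gives a solution to \eqref{ode}. Indeed, choose a continuous angle $\vartheta$ with $\zeta=\sqrt m\cot\vartheta$, and put
\begin{equation}\label{back}
\varrho=\Big(\frac{r^2}{\kappa y}\Big)^{\frac1{p-2}},\qquad\mu=\varrho\cos\vartheta,\qquad\lambda=\frac{\varrho\sin\vartheta}{\sqrt m}.
\end{equation}
Then $\dot\varrho/\varrho=W$, and the above computation can be reversed.

Two facts will be used repeatedly. First,
\begin{equation}\label{log}
\frac d{ds}\log\Big(y\,(m+\zeta^2)^{\frac{p-2}2}\Big)=2-(p-2)z .
\end{equation}
In particular, an orbit can be continued as long as $z$ stays bounded. Second, at a zero of $F$ one has $\dot z=0$ and $\dot F=-(z-\alpha)\dot y$. Therefore,
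\begin{equation}\label{sign}
\hbox{on a nonconstant orbit, $\dot F\neq0$ at each zero of $F$ where $z\neq\alpha$.}
\end{equation}

\begin{lemma}\label{tail}
Let $\alpha\geq0$. Assume that, along an orbit with $y>0$, one has $F>0$ and $\alpha<z<\infty$ for large $s$, and $z\to\alpha$ as $s\to\infty$. Then $\alpha>0$, and there is $\ell\neq0$ such that
$$r^{-\alpha}\lambda\to\ell,\qquad r^{1-\alpha}\lambda'\to\alpha\ell,\qquad\lambda''=O(r^{\alpha-2})\qquad\hbox{as }r\to\infty.$$
\end{lemma}

\pf{Proof}
By \eqref{log}, $s^{-1}\log y\to\kappa>0$. If $\alpha$ were $0$, then $F=z(m+(p-1)\zeta-y)$ would eventually be negative. Hence $\alpha>0$. The inequality $F>0$ gives $0<z-\alpha\leq C/y$, so $z-\alpha$ is integrable near $s=\infty$. The two limits follow. Finally, $F$ is bounded, hence so is $\dot z$, and $r^2\lambda''=\lambda(\dot z+z^2-z)$. \qed

Suppose that the function $U$ given by such an orbit extends to a $C^1$ function on $\R^n$ for which \eqref{ss} is a weak solution. By Lemma \ref{tail}, $u(\cdot,t)\to\ell|x|^\alpha x$ in $C^1_{\rm loc}(\R^n)$ as $t\to0^-$. Thus $\ell^{-1}u(x,|\ell|^{2-p}t)$ is a focusing solution of order $\alpha$.

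\begin{lemma}\label{limit}
Assume that, along a nonconstant orbit with $y>0$, the function $z$ is eventually monotone and tends to a finite limit $z_\infty\neq\alpha$. Then the orbit converges to an equilibrium. If this equilibrium has $y>0$, then it is a hyperbolic sink.
\end{lemma}

\pf{Proof}
By \eqref{log}, the oscillation of $\log y$ on unit intervals is eventually bounded. If $y$ were unbounded, $|F|$ would be large throughout a sequence of unit intervals going to infinity. This contradicts the convergence of $z$. Hence the orbit is bounded. Its $\omega$-limit set is invariant and lies on the line $z=z_\infty$, so $F=0$ on it. This equation determines $y$, and the limit set is a single equilibrium.

If $y>0$ there, then $z_\infty=2/(p-2)$ by \eqref{W}. The Jacobian determinant of \eqref{ds} at this point is $gy(p-2)(z_\infty-\alpha)=gy\kappa>0$. Nonreal eigenvalues would force the orbit to spiral, which the monotonicity of $z$ excludes. So the eigenvalues are real and have the same sign. They are negative, since a nonconstant orbit converges to the equilibrium. \qed

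The next lemma is the source of the power $n^{1/3}$. Define
\begin{equation}\label{const}
\begin{gathered}
z_1=1+\frac{16}k,\qquad L=2+3k(1+z_1)^2,\qquad\eta=\Big(\frac k{1000\,m}\Big)^{\frac13},\\
Z=\frac1{4\eta},\qquad\alpha_0=(1+z_1)\exp\Big(-\frac{\eta^2m}{16L}\Big).
\end{gathered}
\end{equation}
In what follows, ``$m$ large'' means large depending only on $p$. For such $m$, one has $\alpha_0\leq\exp(-cn^{1/3})$. Moreover, $\eta$, $m\alpha_0$, $Z^2/m$ and $Z/(\eta m)$ are as small as we wish.

\begin{lemma}\label{rect}
Let $m$ be large and $\alpha=\alpha_0$. Set $\sigma=\operatorname{sign}(p-2)$ and
$$\mathcal R=\{(z,y):\ z_1\leq\sigma z\leq Z,\ |y-m|\leq\eta m\}.$$
Then $\dot y<0$ in $\mathcal R$, and no arc of an orbit joins the sides $|z|=z_1$ and $|z|=Z$ inside $\mathcal R$. Furthermore,
\begin{equation}\label{Lb}
|\dot y|\leq Ly\qquad\hbox{if }|z|\leq z_1\hbox{ and }y\leq2m.
\end{equation}
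\end{lemma}

\pf{Proof}
For $|z|\leq Z$ we have $m\leq D\leq2m$ and $\frac12\leq g\leq2$. In $\mathcal R$, the last expression in \eqref{W} yields
$$\sigma DW\geq-\eta mz^2+(1-\eta)(1-2\alpha)m|z|\geq\tfrac12m|z|.$$
Hence $\dot y/y\leq2-k|z|/4\leq-k|z|/8$. Also,
$$|F|\leq\eta m|z|+(p-1)|z\zeta|+\alpha y\leq2\eta m|z|,$$
and so $|\dot z|\leq4\eta m|z|$. Along an arc joining the two sides, $\log y$ would decrease by at least
$$\frac{k\,(Z-z_1)}{32\,\eta m}\geq\frac k{256\,\eta^2m}>3\eta>\log\frac{1+\eta}{1-\eta}.$$
This is impossible in $\mathcal R$. In the region described in \eqref{Lb}, one has $|W|\leq3(1+z_1)^2$, and \eqref{Lb} follows. \qed

\pf{Proof of Theorem \ref{high}, case $p>2$}

\emph{Step 1: the orbit issuing from the edge of a hole.} Use the coordinates $v=1/z$ and $Y=yv$. The functions $\dot v$ and $v\dot Y=Y(\dot v+2v-(p-2)vW)$ are smooth in $(v,Y,\alpha)$ near $v=0$. On $v=0$,
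$$\dot v=1-\frac Y{p-1},\qquad v\dot Y=Y(1-Y).$$
Thus the vector field multiplied by $v$ has a saddle at $(0,1)$, with eigenvalues $\frac{p-2}{p-1}$ and $-1$. Let $\Gamma_\alpha$ be the orbit of \eqref{ds} given by the branch of the unstable manifold in $v>0$. It depends continuously on $\alpha\geq0$. Near the saddle $F>0$, since $v^2F\to p-2$.

Since $\dot v\to\frac{p-2}{p-1}$, the orbit starts at a finite value of $s$, which we take to be $0$. There $y\to\infty$, so \eqref{back} gives $\varrho\to0$ as $r\to1^+$. Extend $U$ by $0$ in the unit ball. Then $U\in C^1(\R^n)$ and its flux is continuous across the unit sphere. Hence \eqref{ss} is a weak solution.

\smallskip
\emph{Step 2: shooting.} Call $\alpha\in(0,2/k)$ a \emph{crossing value} if $\Gamma_\alpha$ reaches the line $z=\alpha$ at a finite time and $F>0$ until then. Since $F>0$ on that line, crossing values form an open set. We claim that, if this set is nonempty, its infimum $\alpha$ is the order of a focusing solution.

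By continuous dependence, $F\geq0$ on $\Gamma_\alpha$ as long as $z>\alpha$. By \eqref{sign}, $F>0$ there. The orbit cannot reach $z=\alpha$. Indeed, if $\alpha>0$ then $\alpha$ is not a crossing value, and if $\alpha=0$ then the line $z=0$ is invariant. Thus $\Gamma_\alpha$ exists for all $s>0$, and $z$ decreases to some $z_\infty\geq\alpha$.

Suppose that $z_\infty>\alpha$. Since $F>0$ when $z>0$ and $y=0$, Lemma \ref{limit} shows that $\Gamma_\alpha$ converges to a hyperbolic sink. This sink persists for $\alpha'$ near $\alpha$ and captures $\Gamma_{\alpha'}$, which therefore never reaches $z=\alpha'$. This contradicts the definition of $\alpha$. Hence $z_\infty=\alpha$, and Lemma \ref{tail} proves the claim.

\smallskip
\emph{Step 3: a barrier.} Let $m\geq1$, $0<\alpha\leq\frac12$ and $(p-1)\alpha<1$. We show that $\Gamma_\alpha$ reaches $z=8/k$, and that until then
\begin{equation}\label{bar}
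y<m+(p-1)\zeta\qquad\hbox{and}\qquad F\geq\alpha m .
\end{equation}
The first inequality holds initially, since $y/z\to1$. At a point where $y=m+(p-1)\zeta$ and $z\geq8/k$, one has $F=\alpha y$ and $y\leq D$. Hence $W\geq z-\alpha\zeta$, and
$$\dot y-(p-1)\dot z\leq y\big(2-k(1-\alpha)z+k\alpha+(p-1)\alpha\big)<y\,(4-kz/2)\leq0 .$$
So the first inequality persists. It implies the second one, because
$$F=z\big(m+(p-1)\zeta-y\big)+\alpha y\qquad\hbox{and}\qquad z>\alpha.$$
Consequently $\dot z\leq-\alpha m/(p-1)$, and the value $8/k$ is reached.

\smallskip
\emph{Step 4: $\alpha_0$ is a crossing value for large $m$.} Let $\alpha=\alpha_0$. By Step 3, $z$ decreases from $Z$ to $z_1$ with $y<(1+\eta)m$. By Lemma \ref{rect}, the orbit cannot remain in $\mathcal R$ during this passage, and it cannot enter $\mathcal R$ through the lower side. Hence $y<(1-\eta)m$ when $z=z_1$.

Next, as long as $\alpha\leq z\leq z_1$ and $y\leq(1-\frac\eta2)m$, one has $F\geq\eta mz/2$, and so $\dot z\leq-\eta mz/4$. By \eqref{Lb}, this bound on $y$ lasts for a time $\eta/(2L)$, unless $z$ reaches $\alpha$ earlier. Since
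$$z_1\exp\Big(-\frac{\eta^2m}{8L}\Big)<\alpha_0,$$
the line $z=\alpha_0$ is reached within this time. Step 2 now provides a focusing solution of order less than $\alpha_0$. \qed

\pf{Proof of Theorem \ref{high}, case $p<2$}
Let $m$ be large and $0<\alpha\leq\alpha_0$. Now $g\geq1$ and $\dot y=y(2+kW)$. For $z<0$,
\begin{equation}\label{Fneg}
F=|z|\big(y-m-(p-1)\big)+(p-1)z^2+\alpha y .
\end{equation}

\emph{Step 1: the orbit issuing from the origin.} The point $(z,y)=(0,0)$ is a saddle, with eigenvalues $-n$ and $2$. Let $\Gamma_\alpha$ be the branch of its unstable manifold in $y>0$. It depends continuously on $\alpha$, also at $\alpha=0$. As $s\to-\infty$,
$$y\sim Cr^2,\qquad z\sim-\frac{n\alpha}{(n+2)(m+p-1)}\,y,\qquad F\sim\frac{2\alpha}{n+2}\,y .$$
Hence $\lambda$ and $\mu$ have the same nonzero limit as $r\to0$. So $U$ is $C^1$ near the origin, and the equation holds weakly across it.

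We call \emph{first stage} the part of $\Gamma_\alpha$ before $z$ reaches $-\infty$. There $z<0$, since $\dot z<0$ when $z=0$ and $y>0$. If the first stage ends, the \emph{second stage} starts from $z=+\infty$ and lasts as long as $z>\alpha$.

The function $y$ cannot blow up in finite time during the first stage. Indeed, $|\lambda|$ decreases there, and $\varrho^{p-2}|\lambda|\leq|\lambda|^{p-1}$. By \eqref{ode}, the function $J=\varrho^{p-2}\mu-r^2\lambda/\kappa$ satisfies
$$J'=-\frac mr\varrho^{p-2}(\mu-\lambda)-\frac{(2+\alpha)r\lambda}\kappa .$$
So $|J'|\leq C(1+|J|)$ when $r$ stays in a compact subset of $(0,\infty)$. Therefore $\varrho^{p-2}\mu$, $\varrho$ and $y$ remain bounded there.

Call $\alpha$ a \emph{turning value} if the second stage takes place and $F<0$ at some time during it. Turning values form an open set.

\smallskip
\emph{Step 2: if the first stage ends, then $F>0$ throughout it.} Suppose that $F$ first vanishes at a point $(\bar z,\bar y)$ of the first stage. The preceding arc is the graph of a function $h$ on $[\bar z,0)$. By \eqref{sign}, $\dot F<0$ at this point, and hence $\dot y<0$. So the orbit enters the region
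$$\{\bar z<z<0,\ 0<y<h(z)\}.$$
This region is bounded by the arc itself, by the invariant line $y=0$, and by the segment $\{z=\bar z,\ y<\bar y\}$. On the segment $F<0$, so $\dot z>0$. Thus the orbit is trapped, and the first stage does not end.

\smallskip
\emph{Step 3: all sufficiently small $\alpha$ are turning values.} Set $K=4(m+2)$. The orbit $\Gamma_0$ is the half-line $z=0$. Hence, for small $\alpha>0$, the first stage contains a point with $-1<z<0$ and $y>e^4K$. While $z<0$ and $y\geq K$, equation \eqref{Fneg} gives
$$-\dot z\geq F\geq|z|+(p-1)z^2 .$$
If also $z\geq-2$, then $|W|\leq|z|+F\leq2F$. So $\log y$ decreases by at most $4$ before $z=-2$, and $y\geq K$ until then. If $z\leq-2$ or $z\geq1$, then $\zeta(z-\alpha)\geq z^2/2$. Hence $W\geq0$ and $\dot y\geq2y$ there, whenever $y\geq K$. It follows that the first stage ends with $y\geq K$, and that $\dot y\geq2y$ afterwards as long as $z\geq1$.

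Suppose that $F\geq0$ throughout the second stage. Then $z$ is nonincreasing. It stays above $1$, because $F<0$ when $z=1$ and $y\geq K$. Thus $y\to\infty$ and $F\to-\infty$, a contradiction.

\smallskip
\emph{Step 4: $\alpha_0$ is not a turning value.} Let $\alpha=\alpha_0$, and suppose that the first stage ends. By Step 2, $z$ decreases from $0$ to $-\infty$ with $F>0$. For $z_1\leq|z|\leq Z$, this and \eqref{Fneg} force $y>(1-\eta)m$. If $y\leq(1+\eta)m$ when $z=-z_1$, then the orbit remains in $\mathcal R$ until $z=-Z$, since $\dot y<0$ in $\mathcal R$. This contradicts Lemma \ref{rect}. Hence $y>(1+\eta)m$ when $z=-z_1$.

By \eqref{Lb}, there is then a time interval of length at least $\eta/(4L)$ on which $|z|\leq z_1$ and $(1+\frac\eta2)m\leq y\leq(1+\eta)m$. On this interval, \eqref{Fneg} yields
$$\frac d{ds}(|z|+\alpha_0)\geq F\geq\frac{\eta m}4(|z|+\alpha_0).$$
Therefore $z_1+\alpha_0\geq\alpha_0\exp\big(\eta^2m/(16L)\big)=z_1+1$, which is false.

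\smallskip
\emph{Step 5: conclusion.} Let $\alpha$ be the smallest positive number that is not a turning value. By Steps 3 and 4, it exists and does not exceed $\alpha_0$. Choose turning values $\alpha_j\to\alpha$. By Step 2 and continuous dependence, $F\geq0$ in the first stage of $\Gamma_\alpha$.

We claim that this stage ends. Otherwise, $z$ decreases to a negative limit. The limit is finite, since $F\geq(p-1)z^2/2$ when $-z$ is large. By Lemma \ref{limit}, $\Gamma_\alpha$ converges either to a hyperbolic sink or to the equilibrium $(-1-\frac m{p-1},0)$. A sink would capture $\Gamma_{\alpha_j}$ in its first stage for large $j$, which is impossible.

In the other case, the first stages of the orbits $\Gamma_{\alpha_j}$ contain points with $z<-m$ and with heights $y$ tending to $0$. For $z\leq-m$ and $y\leq m/4$, equation \eqref{W} gives $W\leq-3m/8$, and so $\dot y<0$. By Step 2, these orbits therefore start their second stage at heights tending to $0$. But the orbit that starts from $z=+\infty$ on the line $y=0$ has $F>0$ and crosses $z=\alpha$ in finite time. By continuous dependence, $\alpha_j$ is not a turning value for large $j$. This contradiction proves the claim.

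Since $\alpha$ is not a turning value, $F\geq0$ in the second stage of $\Gamma_\alpha$. By \eqref{sign}, $F>0$ there. If the orbit reached $z=\alpha$ in finite time, then nearby orbits would also complete their second stage with $F>0$. This again contradicts the choice of $\alpha_j$. So the second stage lasts forever, and $z$ decreases to some $z_\infty\geq\alpha$. By \eqref{log}, $y\to\infty$, and then $F>0$ forces $z_\infty=\alpha$. Lemma \ref{tail} provides a focusing solution of order $\alpha\leq\alpha_0$. \qed

\pf{Proof of Theorem \ref{plane}}
Let $m=1$ and let $p$ be large. Set
$$\beta=\frac{21}{\log(k/12)}\leq\frac{30}{\log p}<1,\qquad\alpha=\frac\beta{p-1}<\frac1k .$$
Steps 1--3 of the case $p>2$ hold in every dimension. So it suffices to show that $\alpha$ is a crossing value. Set $P=y(z-\alpha)$. For $z>\alpha$, one has $DW=\zeta P-z^2$ and
$$\frac F{z-\alpha}=1+(p-1)\zeta+\frac{\alpha(1+(p-1)\zeta)-P}{z-\alpha}\geq1+(p-1)\zeta+\frac{\beta-P}{z-\alpha}.$$
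Moreover, since $1+\zeta^2=2\zeta+z^2$,
$$2D+kz^2-(1+\zeta^2)\big(1+(p-1)\zeta\big)=-2z+z^2\big(k-1-(p-1)\zeta\big)<0 .$$
Inserting these relations in $\dot P/P=2-kW-gF/(z-\alpha)$, we obtain
\begin{equation}\label{P}
D\,\frac{\dot P}P\leq-k\zeta P+(1+\zeta^2)\,\frac{P-\beta}{z-\alpha}.
\end{equation}

By \eqref{bar}, $z$ decreases through the interval $[12/k,1]$. On this interval,
$$z-\alpha\geq\frac{11}k,\qquad1+\zeta^2\leq\frac52\,\zeta,\qquad D\leq3k\zeta .$$
Hence \eqref{P} yields $\dot P\leq-P^2/4$. Also $-\dot z\leq(1+\zeta^2)z\leq5z$, so the passage takes a time at least $\frac15\log(k/12)$. Consequently,
$$P\leq\frac{20}{\log(k/12)}<\beta\qquad\hbox{when }z=\frac{12}k.$$
By \eqref{P}, the inequality $P<\beta$ persists as long as $z>\alpha$. Then $F>pz-\beta>\alpha$, and $z$ reaches $\alpha$ in finite time. \qed

\pf{Proof of Corollary \ref{fail}}
Let $u$ be a focusing solution from Theorem \ref{high} or Theorem \ref{plane}. Then
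$$u_t=(-t)^{\frac{(p-1)\alpha-1}\kappa}\,V\big((-t)^{-\frac1\kappa}x\big),\qquad\kappa V=(x\cdot\nabla)U-(1+\alpha)U .$$
The function $V$ is continuous. It does not vanish identically, since $|x|^\alpha x$ is not a stationary solution. A change of variables shows that, for every $\tau>0$,
\begin{equation}\label{notLq}
u_t\notin L^q\big(B_1\times(-\tau,0)\big)\qquad\hbox{if}\quad q\geq\frac{n+\kappa}{1-(p-1)\alpha}.
\end{equation}
In case (i), this threshold is less than $n+3$ for large $n$, since $n\alpha\to0$. In case (ii), it tends to $4$ as $p\to\infty$.

Let $\Omega=B_2$. Choose a smooth radial function $\chi$ that equals $1$ near $\overline B_1$, is positive in $B_2$, and vanishes on $\partial B_2$ with nonzero gradient. The gradient of $\chi|x|^\alpha x$ does not vanish in $\{1\leq|x|\leq2\}$. Hence, for small $\tau$, both $|\nabla u|$ and $|\nabla(\chi u)|$ are bounded away from $0$ in $\{1\leq|x|\leq2\}\times[-\tau,0)$. There $\nabla^2u$ is bounded, and so is $u_t$, by \eqref{hom}. Set $T=1+\tau$ and
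$$\tilde u(x,t)=\begin{cases}t\,\chi(x)\,u(x,-\tau)&\hbox{if }0\leq t\leq1,\\ \chi(x)\,u(x,t-T)&\hbox{if }1\leq t\leq T.\end{cases}$$
Then $\tilde u$ has zero initial and lateral data, and solves \eqref{sys} with a bounded $f$. By \eqref{notLq}, $\tilde u_t\notin L^q(\Omega_T)$. Hence $\dv(|\nabla\tilde u|^{p-2}\nabla\tilde u)\notin L^q(\Omega_T)$ either. \qed

\pf{Proof of Theorem \ref{four}}
The gradient of a weak solution is locally bounded \cite{DF1,Di}, so for the first assertion it suffices to prove \eqref{L4}. Replace $u$ by $(MR)^{-1}u(x_0+Rx,t_0+M^{2-p}R^2t)$. We may thus assume that $M=R=1$.

We use the standard nondegenerate approximation; see \cite{DF1} and \cite[Chapters VIII and IX]{Di}. For $0<\varepsilon<1$, let $u^\varepsilon$ solve
$$u^\varepsilon_t=\dv A,\qquad A=a\nabla u^\varepsilon,\qquad a=(\varepsilon^2+|\nabla u^\varepsilon|^2)^{\frac{p-2}2},$$
in $Q_2$, with $u^\varepsilon=u$ on the parabolic boundary. Then $u^\varepsilon$ is smooth in the interior, and $u^\varepsilon\to u$, $\nabla u^\varepsilon\to\nabla u$ in $L^p(Q_2)$. Moreover, $\sup_{Q_{7/4}}|\nabla u^\varepsilon|$ is bounded in terms of $n$, $N$, $p$ and $\|\nabla u^\varepsilon\|_{L^p(Q_2)}$. Thus, for small $\varepsilon$,
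$$|\nabla u^\varepsilon|+a+|A|\leq C\qquad\hbox{and}\qquad|A|^2\leq Ca\qquad\hbox{in }Q_{7/4},$$
with $C=C(n,N,p)$. Write $w=u^\varepsilon_t$. Below, $\phi$ denotes a cut-off function between the two cylinders in question, with $0\leq\phi\leq1$.

Test the system with $\phi^2w$. Since $A\cdot\nabla w=\frac1p\partial_t(\varepsilon^2+|\nabla u^\varepsilon|^2)^{p/2}$, we obtain
$$\int_{Q_{3/2}}|w|^2\leq C\int_{Q_{7/4}}\big((1+|\nabla u^\varepsilon|^2)^{\frac p2}+|A|^2\big)\leq C .$$
Next, $w_t=\dv(\mathbb A\nabla w)$, where the symmetric tensor $\mathbb A$ has eigenvalues between $a$ and $(p-1)a$. Testing this system with $\phi^2w$ gives
$$\int_{Q_{5/4}}a|\nabla w|^2\leq C\int_{Q_{3/2}}|w|^2\leq C .$$
Finally, test the identity $w=\dv A$ with $\phi^4|w|^2w$, integrating by parts in $x$ only:
\begin{align*}
\int\phi^4|w|^4&\leq3\int\phi^4|w|^2|A||\nabla w|+4\int\phi^3|w|^3|A||\nabla\phi|\\
&\leq\frac12\int\phi^4|w|^4+C\int_{Q_{5/4}}a|\nabla w|^2+C .
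\end{align*}
Hence $\|u^\varepsilon_t\|_{L^4(Q_1)}\leq C$, and \eqref{L4} follows as $\varepsilon\to0$.

For the converse, take the solution of Theorem \ref{plane}, and continue it past $t=0$ in $B_2$ as in Remark \ref{holder}. Extend it to be independent of the remaining $n-2$ variables, and add $N-2$ zero components. Given $q>4$, property \eqref{notLq} in dimension two shows that $u_t\notin L^q_{\rm loc}$ when $p$ is large. \qed

\end{document}
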